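\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\par\noindent{\bf Proof:\/}}{\hfill$\square$\vskip .3cm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\g}{\mathfrak g}
\newcommand{\toro}{\mathfrak t}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Ho}{{\rm H}}
\newcommand{\bH}{{\bf H}}
\newcommand{\K}{{\sf K}}
\newcommand{\id}{{\rm id}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\dist}{\mathop{\rm dist}}

\begin{document}

\title{Convexity of continuous momentum maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
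\maketitle

\begin{abstract}
The convexity theorem of Atiyah, Guillemin and Sternberg remains true when neither the action nor the momentum map is differentiable. Let a torus act by homeomorphisms on a closed connected symplectic manifold, and let the action be generated, in the sense of $C^0$ symplectic topology, by a continuous momentum map. We prove that the image of this map is a convex polytope, that its fibers are connected, and that its components are perfect functions modulo two. For any compact connected Lie group the fibers are connected and the image meets the Weyl chamber in a convex set. These actions need not be conjugate to smooth ones, since their fixed sets need not be manifolds. We also deduce that the classical theorem is stable when the group law holds only approximately.
\end{abstract}

\tableofcontents

\section{Introduction}

When a torus acts in a Hamiltonian way on a closed connected symplectic manifold, the momentum map has connected fibers and its image is a convex polytope. This is the theorem of Atiyah \cite{aty} and Guillemin and Sternberg \cite{gs}. It was extended to compact groups by Kirwan \cite{krw}, and to actions with multi-valued Hamiltonians by Benoist \cite{bns} and Giacobbe \cite{gcb}. Behind these results is the fact that a smooth action can be linearized. As a consequence the components of the momentum map are Morse--Bott functions of even index, and they are perfect \cite{frk,krwb}.

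A Hamiltonian need not be differentiable in order to have a flow. Following M\"uller and Oh \cite{om}, one says that a continuous function generates a flow of homeomorphisms if both are uniform limits of their smooth counterparts. It is hard to predict which theorems survive this limit. Spectral invariants often do \cite{bhs2}, while the Arnold conjecture does not: in dimension at least four a Hamiltonian homeomorphism can have a single fixed point \cite{bhs1}.

The main result of this work is that convexity survives, on every closed connected symplectic manifold. If a continuous torus action has a continuous momentum map, the image is the convex hull of the finite set of values taken at the fixed points (Theorem \ref{torus}). For any compact connected Lie group the fibers are connected and the image in the Weyl chamber is convex (Theorem \ref{chamber}). No local normal form exists in this setting. We construct a circle action of this kind on a projective space whose fixed set is not a manifold.

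The proof has two parts. We first show that the Hamiltonian of a circle action is perfect (Theorem \ref{perfect}), by comparing the flow at a small time with its iterate, the identity. Comparisons between a map and its iterates by Smith theory are due to Seidel \cite{sdl}, \c{C}ineli and Ginzburg \cite{cg}, and Shelukhin and Zhao \cite{sz}; a version for generating functions is in \cite{all}. As Atallah and Shelukhin point out \cite{as}, this theory is not in general stable under $C^0$ limits. Shelukhin \cite{shl} has nevertheless applied power operations to Hamiltonian homeomorphisms of aspherical manifolds. Here we prove a local Smith inequality whose error does not depend on the smooth approximation.

The second part is topological. We show that perfection of all the components of the momentum map forces a form of Kirwan surjectivity, hence connectedness of the fibers. Convexity follows from connectedness, as in Atiyah's proof. The last section contains an application to smooth flows that only approximately form a torus action.

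Three things are not proved here. Perfection is obtained only modulo two. For non-Abelian groups we prove convexity but not polyhedrality. Finally, our Hamiltonians are one-valued.

\section{Normalization}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold, $G$ is a compact connected Lie group, and $T\subset G$ is a maximal torus, of dimension $n$. Homology has coefficients in $\F$. We use singular theory for open subsets of manifolds and \v{C}ech cohomology otherwise, and we write $b(Y)=\dim\Ho^*_c(Y)$.

\subsection{Continuous momentum maps}

\begin{defi}
A flow of homeomorphisms $\vp^t$ is generated by a continuous function $H$ if there are smooth time dependent Hamiltonians $H_k$, with isotopies $\psi_k^t$, such that $H_k\to H$ and $\psi_k^t\to\vp^t$ uniformly on $[0,1]\times M$.

A continuous momentum map for a continuous action of $G$ on $M$ is a continuous equivariant map $\mu:M\to\g^*$ such that, for every $\xi$ in the integral lattice of $\toro$, the flow $\exp(t\xi)$ is generated by $\mu_\xi=\langle\mu,\xi\rangle$.
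\end{defi}

By the formulas for the Hamiltonian of a product and of an inverse, it is enough to check the last condition on a basis of the lattice. We will use the following theorems of Mann, Mostow and Smith; see \cite{brd}.

\begin{fact}\label{smith}
A continuous action of $G$ on $M$ has finitely many orbit types, and $M$ embeds equivariantly in an orthogonal representation. If $Y$ is a locally closed invariant subset of a representation of $T$, and $s\in T$ has order two, then $b(Y^T)\le b(Y^s)\le b(Y)$.
\end{fact}

The next statement shows that the definition gives more than the conjugates of smooth actions. The idea of collapsing an invariant isotropic set comes from \cite{bhs1}.

\begin{prop}
Some complex projective space has a circle action with a continuous momentum map whose fixed set is not a topological manifold.
\end{prop}
\begin{proof}
Let $C$ be a Mazur manifold \cite{mzr}, so that $C\times[0,1]$ is a 5-disc and $\pi_1(\partial C)\ne1$. The rotations of $D^2$ act on $\partial(C\times D^2)=S^5$ with fixed set $\partial C$. Removing an invariant open ball we get an action on a 5-disc $D$ whose fixed set $K$ is three dimensional and not simply connected. Embed $D$ smoothly and equivariantly in an orthogonal representation $V$. Then $D$ is an invariant isotropic disc in $M={\mathbb P}(V_\C\oplus\C)$, and the Hamiltonian $H$ of the linear action $\vp^t$ is constant on $D$.

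Let $D=D_0\supset D_1\supset\cdots$ be concentric discs shrinking to a point $p$. The radial isotopy from $D_j$ to $D_{j+1}$ extends to a Hamiltonian isotopy supported in an arbitrary neighborhood $V_j$ of $D_j$. Let $g_j$ be the composition of the first $j$ time-one maps. Choose the $V_j$ inductively so that they decrease to $p$ and the sets $g_j^{-1}(V_j)$ decrease to $D$. Then $g_j$ converges uniformly to a map that collapses $D$ and identifies $M/D$ with $M$.

Both $\vp^t$ and $H$ descend to the quotient. By uniform continuity the descended objects are the uniform limits of $g_j\vp^tg_j^{-1}$ and $H\circ g_j^{-1}$. One component of the new fixed set is $F_0/K$, where $F_0$ is a projective space in which $K$ has codimension at least three. The collapsed point has a basis of punctured neighborhoods that are all homotopy equivalent by inclusion, with fundamental group $\pi_1(K)\neq 1$. So it is not a manifold point.
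\end{proof}

\subsection{Approximations of the identity}

Let a circle action $\vp^t$, $t\in\R/\Z$, have a continuous momentum map $H$, and fix approximations $\psi_k^t$. If $mt$ is an integer then $(\psi_k^t)^m$ tends uniformly to the identity, but its derivatives are out of control. We need to correct it locally.

\begin{defi}
A sequence $e_k$ is negligible if it consists of time-one maps of Hamiltonian isotopies that tend uniformly to the identity and whose Hamiltonians tend uniformly to zero.

The approximations are normalized if, whenever $0<t<1$, $mt\in\Z$ and $x\in M$, there are a ball $B$ around $x$ and a negligible sequence $e_k$ such that $e_k\circ(\psi_k^t)^m=\id$ on $B$ for large $k$.
\end{defi}

The following lemma is a variant of a device of Buhovsky, Humili\`ere and Seyfaddini \cite{bhs2}.

\begin{lemma}\label{double}
The action $\vp^t\times\vp^{-t}$ on $M\times M$, with momentum map $H(x)-H(y)$, has normalized approximations $\psi_k^t\times(\psi_k^t)^{-1}$.
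\end{lemma}
\begin{proof}
Negligible sequences form a group. Suppose that symplectomorphisms $\theta_k$ tend uniformly to the identity, and that $f$ is the time-one map of an isotopy $f^t$ with Hamiltonian $K_t$. Then $f^{-1}\theta_kf\theta_k^{-1}$ is negligible, because it is generated by $(K_t\circ\theta_k^{-1}-K_t)\circ f^t$.

Put $\chi_k=(\psi_k^t)^m$ and $\theta_k=\chi_k\times\id$. Given $(x,y)$, choose a Hamiltonian diffeomorphism $g$ with $g(x)=y$. Near $(x,x)$ the exchange of the factors is linear in Darboux coordinates, so it is the germ of a Hamiltonian diffeomorphism. Conjugating by $\id\times g$ we obtain $f$ with $f(u,v)=(g^{-1}v,gu)$ near $(x,y)$. On a fixed neighborhood of $(x,y)$, and for large $k$,
$$
f^{-1}\theta_kf\theta_k^{-1}=\chi_k^{-1}\times g\chi_kg^{-1}.
$$
Composing with the negligible sequence $\id\times\chi_kg\chi_k^{-1}g^{-1}$ gives $\chi_k^{-1}\times\chi_k$ there, as required.
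\end{proof}

\subsection{Generating functions}

Choose a Weinstein chart $W=(y,\eta)$ from a neighborhood of the diagonal of $M\times M$ to $T^*M$. We take its differential along the diagonal to be
\begin{equation}\label{midpoint}
(v,v')\longmapsto\Big(\frac{v+v'}2,\ \pm\,\omega(v'-v,\cdot)\Big).
\end{equation}
A generating function of a map $\psi$ close to the identity is a smooth function $S(y,w)$ on $M\times\R^a$ that generates the Lagrangian $W({\rm graph}\,\psi)$. We require $\partial_w(S-Q)$ to be bounded for some nondegenerate quadratic form $Q(w)$. To stabilize $S$ is to add a nondegenerate quadratic form in new variables.

\begin{lemma}\label{gf}
Let $\psi^t$ be a path with Hamiltonian $K_t$ and with graphs in the domain of $W$, and let $S_0$ generate $\psi^0$. Let $H$ be continuous, with $|K_t(x')-H(y(x,x'))|<\ve$ on the graph of $\psi^t$. After stabilization, $S_0$ extends to a path $S_t$ of generating functions of $\psi^t$ such that $|\partial_tS_t-H|\le2\ve$ everywhere.
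\end{lemma}
\begin{proof}
A path $S_t$ exists by Sikorav's theorem \cite{skr,thr}. For the right sign in (\ref{midpoint}) and the right additive constants, the Hamilton--Jacobi equation gives $\partial_tS_t=K_t(x')$ where $\partial_wS_t=0$. Approximate $H$ by a smooth function $H'$. Let $\beta$ be a cutoff that vanishes near $\{\partial_wS_t=0\}$ and equals one outside a slightly larger neighborhood. Now compose $S_t$ with the flow of the vertical field $-\beta\,(\partial_tS_t-H')\nabla_wS_t/|\nabla_wS_t|^2$.
\end{proof}

Given $\ve>0$ we thus obtain $t_0>0$ and, for large $k$, generating functions $S_{k,t}$ of $\psi_k^t$ such that
\begin{equation}\label{speed}
S_{k,0}=Q_k,\qquad |\partial_tS_{k,t}-H|\le\ve\qquad(0\le t\le t_0).
\end{equation}
Let $F$ be the fixed set of the action. By Fact \ref{smith} we can take $t_0$ so small that $F$ is also the fixed set of $\vp^t$ for $0<t\le t_0$.

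If $S$ is a function on $N\times\R^a$, quadratic at infinity along the fibers, and $f\le g$ are continuous functions on $N$, we write
$$
\Ho(S;f,g)=\Ho_*(\{S<g\},\{S<f\}).
$$
Stabilization only shifts the degrees. Morse theory applies to smooth increasing families $g_\theta$ that vary only on a compact set $K\subset N$. If zero is never a critical value of $S-g_\theta$ over $K$, then $\Ho(S;g_0,g_1)=0$. If just one nondegenerate critical point crosses zero, this space is one dimensional.

\section{Perfection for circle action}

In the first three subsections we assume that the approximations are normalized. We fix a dyadic rational $t\in(0,t_0)$ and a power of two $m\ge2$ with $mt\in\Z$. We write $\psi_k=\psi_k^t$ and $S_k=S_{k,t}$.

\subsection{Closed polygons}

Let $\Lambda\subset T^*M^m$ be the image of a small neighborhood of the diagonal $M\subset M^m$ under
$$
(x_j)_{j\in\Z/m}\longmapsto\big(W(x_j,x_{j+1})\big)_{j\in\Z/m}.
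$$
We construct a $\Z/m$-invariant generating function for this Lagrangian.

Decompose $\R^m$ into the constants, the line spanned by $(1,-1,\dots,1,-1)$, and their orthogonal complement $E$. An equivariant tubular neighborhood writes a point $y=(y_j)$ near the diagonal as $(p,e)$, where $p\in TM\otimes E$ and $e\in TM$ is the alternating component. Let $\zeta\in T^*M$ be the component along $e$ of a covector at $y$.

The pair $(p,\zeta)$ is a system of coordinates on $\Lambda$ near $M$. Indeed, by (\ref{midpoint}), a tangent vector $(v_j)$ with $dp=0$ is alternating, and then $d\zeta\ne0$ unless $v=0$. If $\lambda$ is the Liouville form, then $\lambda-d\langle\zeta,e\rangle$ has on $\Lambda$ a primitive $a(p,\zeta)$ that vanishes on $M$. The function
$$
A(p,e,\zeta)=a(p,\zeta)+\langle\zeta,e\rangle
$$
generates $\Lambda$, with auxiliary variable $\zeta$. We regard it as a function on a small invariant neighborhood $N$ of $M$ in the space of triples $(p,e,\zeta)$. Let $\pi:N\to M$ give the vertex $x_1$ of the polygon with coordinates $(p,\zeta)$.

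For $d$ dividing $m$, let $N_d\subset N$ be the fixed set of the shift by $d$. On $N_d\times(\R^a)^d$ define
$$
\cS_k^d=\frac1d\sum_{j=1}^dS_k(y_j,w_j)-\frac1mA.
$$
Then $N_1=M$ and $\cS_k^1=S_k$. The critical points of $\cS^m_k$ are the polygons that are periodic orbits of $\psi_k$.

For $x$ near $F$ the orbit of $x$ under $\vp^t$ is a small polygon. It defines a point $z(x)\in N$ with $\pi(z(x))=x$, and $z(x)=x$ on $F$. These points form a closed subset $Z\subset N$. Over a compact subset of $N$, the critical points of any $C^1$-small perturbation of $\cS_k^m$ by a function on $N$ lie close to $Z$ when $k$ is large. This holds because a limit of such points is an orbit of $\vp^t$.

We will let first $k\to\infty$ and then $h=2^{-i}\to0$. Fix a free ultrafilter on each of the two parameters. ``Almost always'' means for almost all $h$ and, given $h$, for almost all $k$. Limits in $k$, and ultraproducts $\prod^*$, refer to these ultrafilters. For a fixed real number $c$ put
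$$
\Ho^{(d)}(f,g)=\Ho(\cS_k^d;\,c+hf,\,c+hg).
$$

\begin{defi}
Let $F'\subset F$ be empty or a point. A pair of bounded continuous functions $f\le g$ on $N_d$ is admissible if $g>0$ on $F$ and $f>0$ on $F'$.

Property $P_d(R)$ holds if for every admissible pair there is an admissible pair with $f'\le f$ and $g'\le g$ such that $\Ho^{(d)}(f',g')\to\Ho^{(d)}(f,g)$ almost always has rank at most $R$.
\end{defi}

\subsection{Local homology of the identity}

For each $x\in F$ fix a small convex ball $B_x$ and a negligible sequence $e_k$ with $e_k\psi_k^m=\id$ on $B_x$. We take $B_x$ so small that $z$ is defined on its closure and the squared distance from each of its points is strictly convex on it.

By Lemma \ref{gf}, $e_k\psi_k$ has a generating function whose uniform distance from a stabilization of $S_k$ tends to zero. Use it in the last summand of $\cS^m_k$, and call the result $\cS'_k$. The orbits starting in $B_x$ form a connected manifold of critical points of $\cS'_k$. Let $\alpha_k$ be the critical value, and let $\alpha(B_x)=\lim\alpha_k\in[-\infty,\infty]$.

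A {\it bump} in $B=B_x$ is a function with compact support in $B$ of the form
$$
\rho=\max\big(0,\min_iq_i\big),\qquad q_i=a_i-b_i\dist(\cdot,x_i)^2,\quad b_i>0,\quad x_i\in B,
$$
with finitely many $q_i$. Let $\kappa:N\to[0,1]$ be smooth, compactly supported and equal to one near $z(\supp\rho)$. Put $\hat\rho=\kappa\cdot\rho\circ\pi$, and define
$$
\bH(f,g)=\varinjlim_{s\nearrow0}\ {\prod}^*\,\Ho^{(m)}(f+s,g+s).
$$

\begin{lemma}\label{bump}
Let $L>0$. The space $\bH(-L,-L+\hat\rho)$ is one dimensional if $\alpha(B)=c$ and $\max\rho>L$, and is zero otherwise. In the first case, if a bump $\rho'$ is obtained by omitting some of the $q_i$, and $\kappa$ serves for both, the natural map to $\bH(-L,-L+\hat\rho')$ is an isomorphism.
\end{lemma}
\begin{proof}
Put $P_\rho(\sigma)=\prod^*\Ho^{(m)}(\sigma,\sigma+\hat\rho)$. We claim that, for $\sigma<\sigma'<0$, the map $P_\rho(\sigma)\to P_\rho(\sigma')$ has rank one if $\alpha(B)=c$ and $\sigma>-\max\rho$, and is zero if $\alpha(B)\ne c$ or $\sigma<-\max\rho$. This implies the first assertion.

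The conditions on $\sigma,\sigma'$ are open. Hence the claim is unaffected by errors $o(h)$ in the functions that define the pairs, and it passes to uniform limits in $\rho$. We can therefore replace $\cS_k^m$ by $\cS_k'$. By smoothing the concave function $\min q_i$ and then its positive part, we can also assume that $\rho$ is smooth and that its only critical point with $\rho>0$ is a nondegenerate maximum.

Define $\Lambda_\theta$ like $\Lambda$, but with last entry $W(x_m,\vp_\rho^{m\theta}x_1)$, where $\vp_\rho$ is the flow of $\rho$. For small $\theta$ it is generated by a function $A_\theta=a_\theta+\langle\zeta,e\rangle$. The Hamilton--Jacobi equation reads $\partial_\theta A_\theta=m\,\rho\circ\pi_\theta$, where $\pi_\theta$ gives the first vertex. Thus the functions
$$
u_\theta=\kappa\,(A_\theta-A)/m,\qquad 0\le\theta\le h,
$$
increase with $\theta$ and are supported in $K=\supp\kappa\cap\pi^{-1}(\supp\rho)$. Moreover $u_h=h\hat\rho+O(h^2)$.

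Almost always the critical points of $\cS'_k-u_\theta$ over $K$ lie near $Z\cap K$, where $\kappa=1$. They are therefore the solutions $x\in\supp\rho$ of $e_k\psi_k^m(x)=\vp_\rho^{m\theta}(x)$. The left side is $x$. So for small $\theta>0$ these are the critical points of $\rho$. The critical values are $\alpha_k-\theta\rho(x)$, and the maximum of $\rho$ gives a nondegenerate critical point.

Consider the level $c+h\sigma$, with $\sigma<0$. If $\alpha(B)\ne c$ or $\sigma<-\max\rho$, no critical value reaches it. If $\alpha(B)=c$ and $\sigma>-\max\rho$, exactly one crosses it, and $P_\rho(\sigma)$ is one dimensional. In this range the transition maps are isomorphisms: by excision it suffices to raise the level over a small neighborhood of $K$, and no critical value of $\cS_k'$ or $\cS'_k-u_h$ is crossed there. The claim is proved.

For the second assertion, raise the constants $a_i$ of the omitted functions in small steps. This reduces us to the case $\rho\le\rho'\le\rho+L/2$. Then the nonzero map $\bH(-L,-L+\hat\rho)\to P_\rho(-L/2)$ factors through $\bH(-L,-L+\hat\rho')$.
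\end{proof}

Let $F_c=\{x\in F\mid\alpha(B_x)=c\}$. If $x'\in F\cap B_x$, the lemma applied to a small bump centered at $x'$ shows that $x\in F_c$ if and only if $x'\in F_c$. So the $F_c$ are disjoint open and closed subsets of $F$.

\begin{prop}\label{top}
If $F'\subset F_c$, then $P_m(R)$ holds with $R=\dim\Ho^*(F_c,F')$.
\end{prop}
\begin{proof}
Let $(f,g)$ be admissible. Choose $L>\sup|f|$, and $\delta>0$ with $g>\delta$ on $F$ and $f>\delta$ on $F'$. Choose $\kappa$ equal to one near $F$. Take its support so small that $g>\delta$ on it, and $f>\delta$ on the part of it that $\pi$ maps near $F'$.

Cover $F$ by finitely many small balls $U_i=\{\rho_i>L\}$, $i\in I$. Here $\rho_i=\max(0,q_i)$ is centered at a point of $F$ and has maximum $L+\delta$. We take the supports so small that Lemma \ref{bump} applies to every nonzero minimum of the $\rho_i$, and that supports centered in $F_c$ do not meet those centered outside $F_c$. If $F'$ is a point, let it be the center of $U_0$. Otherwise put $\rho_0=0$.

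For a subcover $J\subset I$, which includes $U_0$ if $F'\neq\emptyset$, put
$$
f'=-L+\hat\rho_0,\qquad g_J=-L+\max_{i\in J}\hat\rho_i.
$$
This is an admissible pair below $(f,g)$. Let $U_J$ be the union of the balls of $J$ centered in $F_c$. We claim that, naturally in $J$,
\begin{equation}\label{nerve}
\bH(f',g_J)\simeq\Ho_*(U_J,F').
\end{equation}

Maxima and minima of functions correspond to unions and intersections of sublevel sets. Ultraproducts and direct limits are exact. So there is a Mayer--Vietoris spectral sequence converging to $\bH(-L,g_J)$, whose first page is made of the spaces $\bH(-L,-L+\min\hat\rho_i)$.

A line over $\F$ has no nontrivial automorphism. By Lemma \ref{bump} the first page is therefore the chain complex of the nerve of the good cover of $U_J$. The spectral sequence is the sum of those of the components of the nerve. On one component all generators are represented, almost always, by classes of the same degree, so the higher differentials vanish. Working relative to the vertex $0$ gives (\ref{nerve}).

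By continuity of \v{C}ech cohomology, we can add to any such cover a much finer one $J$, so that $\Ho_*(U_J,F')\to\Ho_*(U_I,F')$ has rank at most $R$. For small $s<0$ the pair $(f'+s,g_J+s)$ is still admissible. In the ultraproduct, its map to $\Ho^{(m)}(f,g)$ factors through $\bH(f',g_J)\to\bH(f',g_I)$.
\end{proof}

\subsection{A uniform Smith inequality}

We now descend from $m$ to $1$. As in \cite{all}, we compare the generating function of the square of a map with the square of its generating function. The dimensions of their homology groups are not bounded as $k\to\infty$, so we compare ranks of maps instead. The loss is a number $e$ that depends only on $N_d$.

\begin{prop}\label{descent}
If $d$ is even, $P_d(R)$ implies $P_{d/2}(R)$.
\end{prop}
\begin{proof}
Let $X$ be the domain of $\cS_k^d$, with the involution $\tau$ given by the shift by $d/2$. Let $Y$ be the square of the domain of $\cS_k^{d/2}$, with the exchange of the factors. Both contain the closed invariant set
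$$
C=\{(v,w,w')\mid v\in N_{d/2},\ \cS_k^{d/2}(v,w)=\cS_k^{d/2}(v,w')\}.
$$
Embed $N_d$ in $\R^{e-1}$. In $X$, the set $C$ is the zero set of the odd map
$$
\Big(v-\tau v,\ \sum_{j\le d/2}S_k(y_j,w_j)-\sum_{j>d/2}S_k(y_j,w_j)\Big)\in\R^e.
$$
In $Y$ it is the zero set of $\big(v-v',\ \cS_k^{d/2}(v,w)-\cS_k^{d/2}(v',w')\big)\in\R^e$.

Fix an integer $J>4e(R+1)$. Extend a given admissible pair on $N_{d/2}$ to a $\tau$-invariant admissible pair $(f_0,g_0)$ on $N_d$. Apply $P_d(R)$ repeatedly, each time replacing the functions by their minima over $\tau$. We get decreasing invariant admissible pairs $(f_i,g_i)$, $0\le i\le J$, such that each step has almost always rank at most $R$ on $\Ho^{(d)}$.

Let $X_i$ be the pair of sublevel sets that defines $\Ho^{(d)}(f_i,g_i)$. Let $Y_i$ be the square of the pair that defines $\Ho^{(d/2)}(f_i,g_i)$. These two pairs have the same intersection $C_i$ with $C$. Suppose that $\Ho^{(d/2)}(f_J,g_J)\to\Ho^{(d/2)}(f_0,g_0)$ has rank at least $r$. We must show that $r\le R$.

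For a pair $P$ with involution put $E(P)=\Ho^*((P\times S^{J-1})/\Z_2)$. It is a module over $\F[u]/u^J$. We make three observations.

\noindent
$\bullet$ The map $E(X_0)\to E(X_J)$ has rank at most $JR$. Indeed, the cells of $\R{\mathbb P}^{J-1}$ build $E(X_i)$ from $J$ copies of $\Ho^*(X_i)$ through exact sequences. Given two consecutive maps of exact sequences $A'\to A\to A''$, the rank of their composition on $A$ is at most the rank of the first on $A''$ plus the rank of the second on $A'$. The bound follows by induction.

\noindent
$\bullet$ The image of $E(Y_0)\to E(Y_J)$ contains a free module $\Phi$ of rank $r$. It is generated by the external Steenrod squares of $r$ homogeneous classes with independent restrictions.

\noindent
$\bullet$ The restrictions from $E(X_i)$ and $E(Y_i)$ to $E(C_i)$ have kernel and cokernel killed by $u^{2e}$. Indeed the complement of $C$ maps equivariantly to $S^{e-1}$. So $u^e$ kills the cohomology of either member of a pair relative to its intersection with $C$.

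By the last observation, the restriction of $u^{2e}\Phi$ to $C_J$ has dimension at least $\dim u^{4e}\Phi$, and it comes from $E(X_0)$. Hence $r(J-4e)\le JR$. By the choice of $J$ this gives $r\le R$.
\end{proof}

\begin{lemma}\label{window}
Let $F'\subset F_c$. Let $f$ be continuous on $M$ and positive on $F'$, and let $g>\max f$ be a positive constant. There are $L,\delta>0$, with $-L\le f$ and $\delta\le g$, such that
$$
\Ho(S_k;c-hL,c+h\delta)\longrightarrow\Ho(S_k;c+hf,c+hg)
$$
almost always has rank at most $\dim\Ho^*(F_c,F')$.
\end{lemma}
\begin{proof}
The two propositions give $P_1$, hence a smaller admissible pair $(f',g')$. Choose $L>\sup|f'|$ and $0<\delta<\min_Fg'$. Choose a smooth $g''$, equal to $\delta$ near $F$, with $-L\le g''\le\min(g',\delta)$. Away from $F$ the graph of $\psi_k$ stays at a positive distance from the diagonal. So no critical point is met in deforming $hg''$ to $h\delta$, and $\Ho^{(1)}(-L,g'')\simeq\Ho^{(1)}(-L,\delta)$. Our map therefore factors through $\Ho^{(1)}(f',g')$.
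\end{proof}

\subsection{Global perfection}

\begin{thm}\label{perfect}
Let a circle act on $M$ with continuous momentum map $H$ and fixed set $F$. Then:

\noindent
{\rm(i)} $b(F)=b(M)$;

\noindent
{\rm(ii)} if $a<a'$, a class in $\Ho_*(\{H<a\})$ that vanishes in $M$ already vanishes in $\{H<a'\}$;

\noindent
{\rm(iii)} $H$ is locally constant on $F$.
\end{thm}
\begin{proof}
The three assertions for the action of Lemma \ref{double} imply those for $M$. This is clear for (i) and (iii). For (ii), multiply the class by a maximum point of $H$ and use the projection on the first factor. So we can assume that the approximations are normalized.

Put $b=b(M)$. For a generating function $S$ the space $V=\Ho(S;-\infty,\infty)$ has dimension $b$. For $1\le i\le b$, let $c_i(S)$ be the infimum of the levels $\ell$ such that $\Ho(S;-\infty,\ell)\to V$ has rank at least $i$. These numbers are 1-Lipschitz for the uniform norm, and $c_i(-S)=-c_{b+1-i}(S)$ by duality \cite{vtb}. Put $c_i(t)=\lim_kc_i(S_{k,t})$. By (\ref{speed}) these are Lipschitz functions of $t$.

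\vskip .2cm\noindent
(i) Fix a dyadic $t$, and let $I_c=\{i\mid c_i(t)=c\}$. Apply Lemma \ref{window} with $f=-1$, $g=1$ and $F'=\emptyset$. The classes coming from $\Ho(S_k;-\infty,c+h\delta)$ contribute at least $|I_c|$ to the rank. Thus $|I_c|\le b(F_c)$, and by Fact \ref{smith}
\begin{equation}\label{count}
b=\sum_c|I_c|\le\sum_cb(F_c)\le b(F)\le b.
\end{equation}
This proves (i). It also shows that $F$ is the union of the $F_c$, and that $|I_c|=b(F_c)$ for every $c$.

\vskip .2cm\noindent
(ii) Suppose that a class violates (ii), and take $2\ve<a'-a$ in (\ref{speed}). Since $|S_k-Q_k-tH|\le\ve t$, the class gives an element $\gamma_k\in\Ho(S_k;-\infty,t(a+\ve))$. This element is nonzero at level $t(a'-\ve)$ and vanishes at a level bounded independently of $k$. Let $c$ be the limit of the infima of the levels at which $\gamma_k$ vanishes.

Almost always $\gamma_k$ is the boundary of a class in $\Ho(S_k;c-hL,c+h\delta)$. The image of that class in $\Ho(S_k;c-h,c+h)$ has nonzero boundary, so it is independent of the classes counted in (i). Hence $|I_c|+1\le b(F_c)$, contradicting (\ref{count}).

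\vskip .2cm\noindent
(iii) The set $F$ has finitely many components. Suppose that $x,x'$ lie in one of them and $H(x')>H(x)$. Take $6\ve<H(x')-H(x)$ in (\ref{speed}). Choose a dyadic $t\in(0,t_0)$ at which the number of distinct values among the $c_i(t)$ is maximal. By continuity, $c_i(t)=c_j(t)$ then implies $c_i(t+h)=c_j(t+h)$ for small dyadic $h$.

Both points lie in the same $F_c$. By (\ref{speed}) we have $|S_{k,t+h}-S_k-hH|\le\ve h$. So almost always the numbers $c_i(S_k+hH)$, $i\in I_c$, lie in an interval of length $3\ve h$. Either they all exceed $c+h(H(x)+\ve)$, or they are all less than $c+h(H(x')-\ve)$. One of these alternatives holds almost always. Changing the signs of $\omega$, $H$, $S_k$, $A$ and $c$ preserves the set $F_c$ and exchanges the alternatives. So we can assume the first.

Apply Lemma \ref{window} with $F'=\{x\}$ and $f=H(x)+\ve-H$. The image in $V$ of the homology of
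$$
\{S_k<c+hf\}=\{S_k+hH<c+h(H(x)+\ve)\}
$$
has dimension less than $\min I_c$. That of $\{S_k<c+h\delta\}$ has dimension at least $\max I_c$. The map in the lemma therefore has rank at least $|I_c|=b(F_c)$. This is impossible, since $\dim\Ho^*(F_c,x)=b(F_c)-1$.
\end{proof}

\section{Connectedness of the zero level}

\subsection{Preliminaries and notations}

From now on the symplectic form enters only through Theorem \ref{perfect}. A locally closed invariant subset $Y$ of a representation of $T$ is called {\it formal} if $b(Y)=b(Y^T)<\infty$. By Fact \ref{smith}, this property passes to open and closed subsets, and to $Y^s$ when $s\in T$ has order two.

\begin{defi}
A tight $G$-space is a compact invariant subset $X$ of a representation of $G$, with a continuous equivariant map $\mu:X\to\g^*$, such that:

\noindent
$\bullet$ for every $\xi\in\toro$, the sets $\{\mu_\xi\le0\}$ and $\{\mu_\xi>0\}$ are formal;

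\noindent
$\bullet$ for integral $\xi$, the function $\mu_\xi$ is locally constant on the fixed set of $\exp(\R\xi)$.
\end{defi}

\begin{lemma}\label{tight}
If $\mu$ is a continuous momentum map on $M$, then $\{\mu_\xi\le c\}$ and $\{\mu_\xi>c\}$ are formal for all $\xi\in\toro$ and $c\in\R$. In particular $M$ is tight.
\end{lemma}
\begin{proof}
Some circle in $T$ has fixed set $M^T$. By Theorem \ref{perfect}, $M$ is formal and $\mu$ is locally constant on $M^T$. Property (ii) of that theorem is preserved by uniform limits, so it holds for all $\mu_\xi$. By continuity of \v{C}ech cohomology it implies that $\Ho^*(M)\to\Ho^*(\{\mu_\xi\le c\})$ is onto.

The values of $b$ on the two sets thus add up to $b(M)$. The values on their fixed parts add up to $b(M^T)=b(M)$. So both inequalities given by Fact \ref{smith} are equalities.
\end{proof}

Let $X$ be tight. Identify the Weyl chamber $\toro_+$ with $\g/G$. Divide it into relatively open cones $\sigma$ by its walls and by the finitely many hyperplanes $\langle\mu(x),\xi\rangle=0$, $x\in X^T$. Put
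$$
\cY=\{(x,\eta)\in X\times\g\mid\mu_\eta(x)\le0\},\qquad\cY_\sigma=\cY\cap(X\times G\sigma).
$$

\begin{lemma}\label{cells}
The set $\cY_\sigma$ and its complement in $X\times G\sigma$ are formal.
\end{lemma}
\begin{proof}
Counting dimensions shows that $\Ho_c^*(\{\mu_\xi>0\})$ injects in $\Ho^*(X)$, and that its dimension is constant for $\xi\in\sigma$. These groups are the stalks of a subsheaf of a constant sheaf on $\sigma$. So the subsheaf and the quotient are both constant. It follows that the two parts of $X\times\sigma$ defined by $\mu_\xi>0$ and $\mu_\xi\le0$ are formal.

The sets in the statement are bundles with these fibers over an adjoint orbit. The orbit has a cell decomposition with one cell for each $T$-fixed point. Hence each set $Y$ satisfies $b(Y)\le b(Y^T)$, and equality follows from Fact \ref{smith}.
\end{proof}

\subsection{Brief digression on Morava K-theory}

We need an equivariant theory that behaves well under finite coverings of tori. Ordinary cohomology modulo two does not. We use instead the 2-periodic Morava K-theory $\K$ at the prime two, of large height; see \cite{wrg,hkr}.

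We take $\K$ with compact supports and in its \v{C}ech form, graded by parity. The spaces $Y$ below have bounded dimension and finite $b(Y)$. For large height the Atiyah--Hirzebruch spectral sequence collapses, and $\dim_{\F}\K(Y)=b(Y)$. The Borel theory $\K_T(Y)$ is the inverse limit over the usual compact approximations of $BT$. The terms are finite dimensional, so long exact sequences pass to the limit.

The theory is complex oriented, and
$$
R=\K^0(BT)=\F[[x_1,\dots,x_n]].
$$
The linear part of the Euler class of a character is the character modulo two. The formal group has finite height. This has two consequences: nontrivial characters have nonzero Euler class, and for a surjection of tori $T\to T'$ the ring $R$ is flat over $R'=\K^0(BT')$.

\begin{lemma}\label{morava}
{\rm(a)} If $Y$ is formal, $\K_T(Y)$ is a finite free $R$-module and injects in $\K_T(Y^T)$. If $T$ acts through $T'$, then $\K_T(Y)=R\otimes_{R'}\K_{T'}(Y)$.

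\noindent
{\rm(b)} Let $Y'\subset Y$ be closed. If $Y$, $Y'$ and $Y\setminus Y'$ are formal and $b(Y)=b(Y')+b(Y\setminus Y')$, then $\K_T(Y)\to\K_T(Y')$ is onto.

\noindent
{\rm(c)} For every non-maximal prime $\mathfrak p\subset R$ there is $s\in T$ of order two such that $\K_T(Y)_{\mathfrak p}=\K_T(Y^s)_{\mathfrak p}$ for all $Y$.
\end{lemma}
\begin{proof}
If a space has a nowhere zero equivariant map to a complex representation, the Euler class of the representation kills its $\K_T$. Apply this to $Y\setminus Y^T$ and the moving part of the ambient representation. We find that restriction to $Y^T$ is an isomorphism up to torsion, so $\K_T(Y)$ has rank $b(Y^T)$.

The spectral sequence of the fibration over $BT$ starts from the free module $\Ho^*(BT)\otimes\K(Y)$, of rank $b(Y)$. A nonzero differential would lower the rank, so there is none. Hence $\K_T(Y)$ is free on any lift of a basis of $\K(Y)$, and (a) follows.

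In (b) the connecting map has torsion image in a free module, so it is zero.

For (c), consider the characters whose Euler classes lie in $\mathfrak p$. They cannot span the character lattice modulo two, because their Euler classes would then generate the maximal ideal. So they are all trivial on some $s$ of order two. The Euler class of the $(-1)$-eigenspace of $s$ in the ambient representation is then outside $\mathfrak p$, and it kills $\K_T(Y\setminus Y^s)$.
\end{proof}

\subsection{Kirwan surjectivity}

Filter $\cY$ by the dimension of the cones. We obtain a spectral sequence converging to $\K_T(\cY)$, whose first page is a complex
\begin{equation}\label{complex}
C^0\to C^1\to\cdots\to C^n,\qquad C^i=\bigoplus_{\dim\sigma=i}\K_T(\cY_\sigma).
\end{equation}
By Lemmas \ref{cells} and \ref{morava} the $C^i$ are free. Moreover $\K_T(\cY_\sigma)$ is the image of $\K_T(X\times G\sigma)$ in $\K_T(\cY_\sigma^T)$.

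Thus (\ref{complex}) is the cellular complex that computes $\Ho_c^*(\toro_+;\cQ)$, for a sheaf $\cQ$ which is constant on each cone. The stalk $\cQ_\xi$ is the image of the restriction map
$$
\K_T(X\times G\xi)\longrightarrow\K_T\big(\{(x,\eta)\in X^T\times(G\xi\cap\toro)\mid\mu_\eta(x)\le0\}\big).
$$
The next proof uses depth, in the manner of Atiyah \cite{aty74} and Bredon \cite{brd74}.

\begin{prop}\label{exact}
For every tight $G$-space, $\Ho^i_c(\toro_+;\cQ)=0$ when $i<n$.
\end{prop}
\begin{proof}
We use induction on $\dim G$, and then on the number of stabilizers of the $T$-action on $X$. There is nothing to prove if $n=0$. We can assume that $X$ is connected. Let $K$ be the subgroup of the center of $G$ that acts trivially on $X$.

Suppose first that $K$ contains a circle $\exp(\R\eta)$. Then $\mu_\eta$ is a constant $a$, and we project $\toro_+$ along $\eta$. If $a=0$, then $X$ is tight for the quotient group, with a sheaf $\cQ'$. By flatness $\cQ$ is the pull back of $R\otimes_{R'}\cQ'$. The projection shifts the degrees by one, and induction applies.

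If $a\ne0$, consider a line parallel to $\eta$. On it $\cQ$ is the image of a constant sheaf in a finite sum of constant sheaves on nested closed half-lines. So it has a finite filtration whose quotients are constant sheaves on closed half-lines. These have no cohomology with compact supports, and hence neither has $\cQ$.

If $K$ is finite, flatness allows us to divide by it. So let $K=1$. Let $\mathfrak p$ be a non-maximal prime, let $s$ be as in Lemma \ref{morava}(c), and let $G'$ be the identity component of the centralizer of $s$. Then $X^s$ is a tight $G'$-space, with a sheaf $\cQ'$ on the chamber $\toro'_+$. The set $(G\xi)^s$ is the union of the $G'$-orbits in the fiber over $\xi$ of the finite proper map $r:\toro'_+\to\toro_+$. Therefore $\cQ_{\mathfrak p}=(r_*\cQ')_{\mathfrak p}$.

If $s$ is not central, then $\dim G'<\dim G$. If $s$ is central, then $X^s\ne X$, so $X^s$ has fewer stabilizers. In both cases induction gives $\Ho^i_c(\toro_+;\cQ)_{\mathfrak p}=0$ for $i<n$.

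So the cohomology of (\ref{complex}) has finite length in degrees less than $n$. The complex consists of $n+1$ finite free modules over a local ring of depth $n$. By the acyclicity lemma of Peskine and Szpiro \cite{ps}, such a complex is exact in those degrees.
\end{proof}

\begin{thm}\label{connected}
Let $\mu$ be a continuous momentum map for an action of $G$ on $M$. Then $\K_T(M)\to\K_T(\mu^{-1}(0))$ is onto, and $\mu^{-1}(0)$ is connected or empty.
\end{thm}
\begin{proof}
By Proposition \ref{exact} the map $C^n\to\K_T(\cY)$ is onto. Each $\K_T(\cY_\sigma)$ is a quotient of $\K_T(M\times G\sigma)$. So $\K_T(M\times\g)\to\K_T(\cY)$ is onto.

The complement of $\mu^{-1}(0)\times\g$ in $\cY$ is a bundle of closed half-spaces. It is equivariantly a product with $[0,\infty)$, so its $\K_T$ vanishes. Hence $\K_T(M\times\g)\to\K_T(\mu^{-1}(0)\times\g)$ is onto. The first assertion follows by the Thom isomorphism.

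If $\mu^{-1}(0)$ were disconnected, it would carry an equivariant class that restricts to $1$ at one point and to $0$ at another. Such a class cannot extend to the path connected space $M$.
\end{proof}

\section{Convexity for compact group and torus action}

\subsection{Convexity in the Weyl chamber}

\begin{thm}\label{chamber}
Let a compact connected Lie group $G$ act continuously on a closed connected symplectic manifold $M$, with continuous momentum map $\mu$. Then the fibers of $\mu$ are connected, and $\Delta(M)=\mu(M)\cap\toro_+^*$ is convex.
\end{thm}
\begin{proof}
Let $M'$ be a closed connected smooth Hamiltonian $G$-manifold, with momentum map $\mu'$. After reversing the symplectic form of $M'$, the map $\mu-\mu'$ is a continuous momentum map on $M\times M'$. By Theorem \ref{connected} its zero level is connected.

If $M'$ is the coadjoint orbit of $\lambda$, this level is $G\times_{G_\lambda}\mu^{-1}(\lambda)$. The stabilizer $G_\lambda$ is connected, so $\mu^{-1}(\lambda)$ is connected. For general $M'$, projecting the level to the chamber shows that $\Delta(M)\cap\Delta(M')$ is connected.

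Let $I$ be a segment with endpoints in $\Delta(M)$, and let $\ve>0$. We construct $M'$ so that $\Delta(M')$ contains $I$ and lies within $2\ve$ of it.

Let $V$ be a faithful unitary representation, and let $G$ act by left multiplication on $M_0={\mathbb P}({\rm End}\,V\oplus{\rm End}\,V^*)$. The point $[\id,\id]$ has zero momentum and finite stabilizer. So after rescaling, the momentum image of $M_0$ lies in the ball of radius $\ve$ and contains a ball of some radius $r>0$ around the origin.

Choose a segment of rational direction in the open chamber, at Hausdorff distance less than $r$ from $I$. By symplectic induction it equals $\Delta(M_1)$ for a manifold $M_1=G\times_TS^2$. The projection $\g^*\to\toro^*_+$ does not increase distances, so $M'=M_0\times M_1$ has the required property.

Thus $\Delta(M)$ contains a connected set that joins the endpoints of $I$ and stays within $2\ve$ of $I$. Since $\Delta(M)$ is closed and $\ve$ is arbitrary, $I\subset\Delta(M)$.
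\end{proof}

\subsection{The momentum polytope}

\begin{thm}\label{torus}
Let a torus $T$ act continuously on a closed connected symplectic manifold $M$, with continuous momentum map $\mu$. Then $b(M^T)=b(M)$, and $\mu$ is constant on each of the finitely many components of $M^T$. The image of $\mu$ is the convex hull of these values, and the fibers of $\mu$ are connected.
\end{thm}
\begin{proof}
The statements about $M^T$ were shown in the proof of Lemma \ref{tight}. By Theorem \ref{chamber} the image is convex and the fibers are connected. Every nonempty set $\{\mu_\xi\le c\}$ is compact and formal, so it contains a fixed point. Hence every linear function attains its minimum over $\mu(M)$ on $\mu(M^T)$.
\end{proof}

\section{Stability}

What remains of the classical theorem if smooth Hamiltonian flows are only almost periodic, and only almost commute? When the errors are measured in the $C^0$ sense, one cannot differentiate them and average to obtain a nearby smooth action. The results above give an answer that needs no bound on derivatives.

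\begin{thm}
Fix $(M,\omega)$, an integer $n$ and a modulus of continuity. For every $\ve>0$ there is $\delta>0$ with the following property. Let $\mu_1,\dots,\mu_n$ be smooth functions, with Hamiltonian flows $\vp_i^t$. Assume that the $\mu_i$ and the maps $\vp_i:[0,1]\times M\to M$ have the given modulus of continuity, and that, for all $i,j$ and all $s,t\in[0,1]$,
$$
\dist(\vp_i^1,\id)<\delta,\qquad\dist(\vp_i^s\vp_j^t,\vp_j^t\vp_i^s)<\delta,\qquad|\mu_i\circ\vp_j^t-\mu_i|<\delta.
$$
Then the image of $(\mu_1,\dots,\mu_n)$ is within Hausdorff distance $\ve$ of a convex polytope with at most $b(M)$ vertices.
\end{thm}
\begin{proof}
Otherwise take a sequence of counterexamples with $\delta\to0$, and normalize the functions to vanish at a given point. By the Arzel\`a--Ascoli theorem, the functions and the flows converge uniformly along a subsequence. The limit flows are commuting circle actions, and the limit functions are invariant and generate them. So the limit is a continuous torus action with a continuous momentum map.

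By Theorem \ref{torus} its image is a convex polytope with at most $b(M)$ vertices. The images of the counterexamples converge to this polytope, which is a contradiction.
\end{proof}

The common modulus of continuity cannot be dropped. Let $\rho$ be a smooth function onto $[0,1]$ supported in a ball of diameter less than $\delta$. Then $\rho$ and $\rho^2$ satisfy the three inequalities, and the image of $(\rho,\rho^2)$ is an arc of a parabola.

\end{document}
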